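\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
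\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}

\title[Fourier--Mukai partners of threefolds]{Fourier--Mukai partners of threefolds with numerically nontrivial canonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the Fourier--Mukai partners of every smooth complex projective threefold whose canonical class is not numerically trivial.
Two such threefolds are derived equivalent if and only if they have crepant fibrations over a common base of positive dimension with derived equivalent generic fibers.
The main step is an extension theorem: every Fourier--Mukai partner of the generic fiber of a crepant fibration has a smooth projective model which is derived equivalent to the total space.
The special fibers may be reducible, non-reduced or of excess dimension.
It follows that every partner is obtained by flops from a fine moduli space of twisted stable sheaves, and that the derived category of a smooth minimal threefold of positive Kodaira dimension is determined by that of its generic Iitaka fiber.
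\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
A \emph{Fourier--Mukai partner} of a smooth projective variety $X$ is a smooth projective variety $Y$ with $D^b(Y)\cong D^b(X)$.
Determining the partners of a given variety is a basic problem on derived categories.
Bondal and Orlov \cite{BO} proved that $X$ is its only partner when $K_X$ or $-K_X$ is ample.
For surfaces the problem was solved by Bridgeland and Maciocia \cite{BM01} and Kawamata \cite{Kaw}, after the work of Mukai \cite{Muk} and Orlov \cite{Orl} on K3 and abelian surfaces.
If $K_X\not\equiv0$, the nontrivial partners of a surface $X$ are relative moduli spaces on a relatively minimal elliptic fibration.

For threefolds, flops give further partners \cite{Bri02}, sometimes infinitely many \cite{Les}.
Kawamata \cite{Kaw} showed that flops account for all partners when $K_X$ or $-K_X$ is big, and Toda \cite{Tod} determined the partners of threefolds of Kodaira dimension two.
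To our knowledge, no general answer was known in Kodaira dimension one, zero or $-\infty$.

One difficulty is to construct partners from a fibration.
Bridgeland and Maciocia \cite{BM02} proved that, for a flat relatively minimal fibration of a threefold in genus one curves, K3 surfaces or abelian surfaces, a fine three-dimensional relative moduli space which dominates the base is a partner.
However, a moduli space which is fine on the generic fiber can acquire strictly semistable sheaves on reducible fibers.
Moreover, the fibration attached to an arbitrary equivalence is only a rational map.
Equivalences of generic fibers were known to lift in special situations, such as generic elliptic Calabi--Yau threefolds \cite{Cal, Mor}.

In this paper we solve the classification problem for all threefolds with $K_X\not\equiv0$.
We never study the singular fibers themselves.
Instead, we push sheaves forward to the smooth total space and impose there a stability condition built from the equivalence of the generic fibers.

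\subsection{Results}
Let $B$ be a smooth projective variety and let $D$ be a $\bQ$-divisor on $B$.
A \emph{crepant fibration} of $X$ over $(B,D)$ is an almost holomorphic map $X\dashrightarrow B$ with connected fibers such that the pullbacks of $K_X$ and $D$ to the closure of its graph are numerically equivalent (Definition \ref{def:crepant}).
We write $X_\eta$ for the generic fiber.
It is a smooth projective variety over $\bC(B)$ with numerically trivial canonical class.

Our first result extends partners of the generic fiber across all special fibers.

\begin{theorem}[Theorem \ref{thm:extension}]\label{thm:intro-extension}
Let $X$ be a smooth projective threefold with a crepant fibration over $(B,D)$, where $\dim B\ge1$.
Let $T$ be a Fourier--Mukai partner of $X_\eta$ over $\bC(B)$.
Then there is a smooth projective threefold $M$ with a crepant fibration over $(B,D)$ such that
\[
M_\eta\cong T \qquad\text{and}\qquad D^b(M)\cong D^b(X).
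\]
One can take $M$ to be a connected component of a fine moduli space of twisted stable sheaves on $X$.
\end{theorem}

Here ``twisted'' means that Gieseker stability is twisted by a vector bundle; no Brauer class is involved.
The existence of a smooth crepant model of $T$ is part of the conclusion.
Our main result is the following classification.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro-main}
Let $X$ and $Y$ be smooth projective threefolds with $K_X\not\equiv0$.
The following are equivalent.
\begin{enumerate}
\item $D^b(X)\cong D^b(Y)$.
\item $X$ and $Y$ have crepant fibrations over a common pair $(B,D)$ with $\dim B\ge1$, and $D^b(X_\eta)\cong D^b(Y_\eta)$ over $\bC(B)$.
\item $Y$ is obtained by finitely many flops from one of the moduli spaces $M$ of Theorem \ref{thm:intro-extension}.
\end{enumerate}
\end{theorem}

The threefold $X$ need not be minimal, and it may be uniruled.
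When $\dim B=3$, condition (2) says that $X$ and $Y$ are $K$-equivalent.
Otherwise the geometric generic fiber is a genus one curve or a K3, Enriques, abelian or bielliptic surface.
For minimal threefolds the answer takes a simpler form.

\begin{theorem}[Corollary \ref{cor:iitaka}]
Two smooth projective minimal threefolds of positive Kodaira dimension are derived equivalent if and only if the generic fibers of their Iitaka fibrations are derived equivalent over some $\bC$-isomorphism of the function fields of the bases.
\end{theorem}

\subsection{Relation to earlier methods}
The implication from (1) to (2) starts from Kawamata's observation \cite{Kaw} that the two canonical classes agree on the support of a Fourier--Mukai kernel.
Supports of kernels were also used to compare fibrations by Toda \cite{Tod} and by Lieblich and Olsson \cite{LO20}.
We apply Campana's quotient theorem \cite{Cam} to the relation generated by the support.

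Twisted stability is due to Matsuki and Wentworth \cite{MW} and Yoshioka \cite{Yos}.
The coprimality test for fineness goes back to Mukai \cite{Muk}.
Our point is that an equivalence of generic fibers always provides a twist for which this test succeeds on all of $X$.
The treatment of K3 surfaces over non-closed fields follows \cite{Muk, Orl, LO15}.
The smoothness of the moduli space is proved by the method of \cite{BM02, BKR}.

\subsection{Future directions}
We do not classify the partners of threefolds with $K_X\equiv0$.
For these the base attached to an equivalence can be a point.
Theorem \ref{thm:intro-extension} does apply to every fibration of such a threefold, but it does not account for partners of other origins.

The dimension enters through the estimate $2n-2\le n+1$, which compares the square of the boundary of an $n$-dimensional moduli space with the bound in \cite[Theorem 6.1]{BM02}.
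An extension to fourfolds would need a new way to control this boundary.

\subsection{Organization of the paper}
Section \ref{sec:prelim} recalls twisted stability and Fourier--Mukai transforms, and Section \ref{sec:setting} introduces crepant fibrations.
In Section \ref{sec:support} we attach crepant fibrations to an equivalence.
In Section \ref{sec:generic} we realize the partners of the generic fiber by families of stable sheaves.
The main theorems are proved in Section \ref{sec:classification}.
Appendix \ref{sec:appendix} proves the form of the Bridgeland--Maciocia criterion that we use.

\subsection{Notations and conventions}
\begin{itemize}
\item Varieties are geometrically integral. They are defined over $\bC$ unless another field is named.
\item Functors are derived. Equivalences are exact and linear over the ground field.
\item The symbol $\equiv$ denotes numerical equivalence. It can be tested after pullback by a surjective morphism of projective schemes. We often omit pullbacks from the notation.
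\item We write $\chi(E,F)=\sum_i(-1)^i\dim\Ext^i(E,F)$. We call $E$ and $F$ \emph{orthogonal} if $\Ext^*(E,F)=\Ext^*(F,E)=0$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Twisted stability}
Let $V$ be a smooth projective variety over a field $k$ of characteristic zero.
Fix an ample divisor $H$ and a nonzero vector bundle $G$ on $V$.
For a nonzero sheaf $E$ of dimension $d$ on $V_{\bar k}$, define a positive integer $r(E)$ and a polynomial $P_G(E)$ by
\[
\chi(E(nH))=r(E)\frac{n^d}{d!}+\text{lower terms},\qquad P_G(E)(n)=\chi(G,E(nH)).
\]
We use the same notation for numerical classes.

\begin{definition}
The sheaf $E$ is \emph{semistable} if it is pure and
\[
P_G(F)(n)/r(F)\le P_G(E)(n)/r(E)\qquad(n\gg0)
\]
for every subsheaf $0\ne F\subsetneq E$.
It is \emph{stable} if these inequalities are strict.
We call $E$, or its class, \emph{coprime} if $\gcd(\chi(G,E),r(E))=1$.
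\end{definition}

Since $P_G(E)$ has leading coefficient $\rk(G)r(E)/d!$, being coprime depends only on $P_G(E)$.
Stability is open in flat families.
A nonzero map between stable sheaves with the same polynomial is an isomorphism.

\begin{theorem}[{\cite[Section 4]{Sim}, \cite[Section 2]{Yos}}]
The S-equivalence classes of semistable sheaves with $P_G(E)=P$ have a projective coarse moduli scheme $\cM_V(P)$.
\end{theorem}

Over a non-closed field this scheme is obtained by Galois descent.

\begin{lemma}\label{lem:fine}
A coprime semistable sheaf is stable.
If $P$ is the polynomial of a coprime class, then $\cM_V(P)$ is a fine moduli scheme over $k$.
\end{lemma}
\begin{proof}
Suppose that $0\ne F\subset E$ and $P_G(F)/r(F)=P_G(E)/r(E)$.
The constant terms give $\chi(G,F)r(E)=\chi(G,E)r(F)$, so $r(E)$ divides $r(F)$.
Hence $r(F)=r(E)$ and $P_G(E/F)=0$, that is, $F=E$.

The moduli stack is therefore a $\mathbb{G}_m$-gerbe over $\cM_V(P)$.
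Tensor its universal sheaf with the classes $[G^\vee]$ and $([\cO(H)]-[\cO])^d$ and take determinants of cohomology.
This gives line bundles of weights $\chi(G,E)$ and $r(E)$.
A product of powers of them has weight one, so a universal sheaf exists on $\cM_V(P)\times V$.
\end{proof}

\subsection{Fourier--Mukai transforms}
Over any field, an equivalence between derived categories of smooth projective varieties is an integral functor $\Phi_\cP$ \cite{Orl}.
It remains an equivalence after a field extension.

\begin{theorem}[{\cite{Bri99}, \cite[Theorem 3.1]{BM02}}]\label{thm:criterion}
Let $M$ and $V$ be smooth projective varieties of the same dimension, and let $\cE$ be a sheaf on $M\times V$ which is flat over $M$.
Then $\Phi_\cE\colon D^b(M)\to D^b(V)$ is an equivalence if and only if the sheaves $\cE_m$ are simple, pairwise orthogonal, and satisfy $\cE_m\otimes\omega_V\cong\cE_m$.
\end{theorem}

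Over a non-closed field of characteristic zero, the conditions are tested at geometric points.

\begin{lemma}[{\cite[Section 2]{Kaw}, \cite[Section 6.1]{Huy}}]\label{lem:support}
Let $\Phi_\cP\colon D^b(X)\to D^b(Y)$ be an equivalence and put $\Gamma=\Supp\cP$.
The kernel of the inverse has the same support.
Both projections from $\Gamma$ are surjective with connected fibers, and $K_X\equiv K_Y$ on $\Gamma$.
\end{lemma}

Two smooth projective varieties are \emph{$K$-equivalent} if their canonical divisors have linearly equivalent pullbacks to a common resolution.

\begin{theorem}[{\cite{Bri02}, \cite[Theorems 1.7 and 4.6]{Kaw}}]\label{thm:flops}
$K$-equivalent smooth projective threefolds are connected by finitely many flops, and they are derived equivalent.
\end{theorem}

\subsection{Quotients by connected families}

\begin{theorem}[{\cite{Cam}, \cite[Theorem IV.4.16]{Kol}}]\label{thm:quotient}
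Let $X$ and $Y$ be normal projective varieties.
Let $\Gamma\subset X\times Y$ be a closed subset which surjects onto both factors and has connected fibers $\Gamma_y\subset X$.
Call two points of $X$ equivalent if they are joined by a finite connected chain of sets $\Gamma_y$.
Then there are a dense open subset $X^\circ\subset X$ and a proper surjective morphism $X^\circ\to B^\circ$ whose fibers are equivalence classes.
\end{theorem}

\section{Setting}\label{sec:setting}

\begin{definition}\label{def:crepant}
Let $X$ and $B$ be smooth projective varieties and let $D$ be a $\bQ$-divisor on $B$.
A \emph{crepant fibration} of $X$ over $(B,D)$ is a rational map $f\colon X\dashrightarrow B$ with the following properties.
\begin{enumerate}
\item There are dense open subsets $X^\circ\subset X$ and $B^\circ\subset B$ such that $f\colon X^\circ\to B^\circ$ is a smooth projective surjective morphism with connected fibers.
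\item On the closure $W_X\subset X\times B$ of the graph of $f$, we have $K_X\equiv D$.
\end{enumerate}
\end{definition}

We shrink $B^\circ$ freely.
For any $b\in B$, put $X_b=\{x\in X\mid(x,b)\in W_X\}$.

\begin{example}\label{ex:morphism}
Let $f\colon X\to Z$ be a surjective morphism with connected fibers onto a normal projective variety.
Suppose that $K_X\equiv f^*D_Z$ for a $\bQ$-Cartier divisor $D_Z$.
Then $f$ gives a crepant fibration over any resolution of $Z$, equipped with the pullback of $D_Z$.
This covers every fibration of a variety with $K_X\equiv0$.
By the abundance theorem for threefolds, it also covers the Iitaka fibration of a smooth minimal threefold.
\end{example}

\begin{lemma}\label{lem:fibers}
If $b\in B^\circ$, then $X_b$ is the fiber of $X^\circ\to B^\circ$.
If $b\notin B^\circ$, then $X_b\cap X^\circ=\emptyset$.
In both cases $K_X$ is numerically trivial on $X_b$.
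\end{lemma}
\begin{proof}
The graph of $X^\circ\to B^\circ$ is closed in $X\times B^\circ$ by properness, and it is closed in $X^\circ\times B$.
This proves the first two assertions.
The third follows from condition (2).
\end{proof}

\begin{lemma}\label{lem:unique}
Suppose that $X$ and $Y$ have crepant fibrations over $(B,D)$ with $X_\eta\cong Y_\eta$ over $\bC(B)$.
Then $X$ and $Y$ are $K$-equivalent.
\end{lemma}
\begin{proof}
Take a common resolution $V$ of $W_X$ and $W_Y$ over $B$.
On $V$ we have $K_X\equiv D\equiv K_Y$, so $E=K_{V/Y}-K_{V/X}$ is numerically trivial.
The pushforward of $E$ to $X$ and that of $-E$ to $Y$ are effective.
By the negativity lemma, $E$ and $-E$ are effective.
Hence $E=0$.
\end{proof}

\section{Fibrations attached to an equivalence}\label{sec:support}

In this section $X$ and $Y$ are smooth projective varieties of any dimension.
We fix an equivalence $\Phi_\cP\colon D^b(X)\to D^b(Y)$ and put $\Gamma=\Supp\cP$.

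\begin{lemma}\label{lem:two-maps}
There are dense open subsets $X^\circ\subset X$ and $Y^\circ\subset Y$, a smooth affine variety $B^\circ$, and smooth projective surjections $f\colon X^\circ\to B^\circ$ and $g\colon Y^\circ\to B^\circ$ with connected fibers, such that
\begin{equation}\label{eq:saturated}
\Gamma\cap(X^\circ\times Y)=\Gamma\cap(X\times Y^\circ)\subset X^\circ\times_{B^\circ}Y^\circ .
\end{equation}
They can be chosen so that $K_X\equiv K_Y$ on the closure of $X^\circ\times_{B^\circ}Y^\circ$ in $X\times Y$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:support}, Theorem \ref{thm:quotient} applies to $\Gamma$.
Let $f\colon X^\circ\to B^\circ$ be the resulting morphism.
A set $\Gamma_y$ which meets $X^\circ$ lies in one fiber of $f$.
Thus $Y^\circ=\{y\mid\Gamma_y\subset X^\circ\}$ is open and nonempty, and the equality in \eqref{eq:saturated} holds.
Denote the set in that equality by $\Gamma^\circ$.

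The image of $\Gamma^\circ$ in $B^\circ\times Y^\circ$ is proper and bijective over $Y^\circ$.
By Zariski's main theorem it is the graph of a morphism $g\colon Y^\circ\to B^\circ$.
The map $\Gamma^\circ\to B^\circ$ is proper and surjective with connected fibers, and $\Gamma^\circ\to Y^\circ$ is surjective.
So $g$ is also proper and surjective with connected fibers.
After shrinking, $B^\circ$ is smooth and affine and both maps are smooth.

Let $C_j$ be the projective scheme of chains $(x_0,y_0,\dots,x_j,y_j)$ such that all pairs $(x_i,y_i)$ and $(x_{i+1},y_i)$ lie in $\Gamma$.
By Lemma \ref{lem:support}, the canonical classes of the factors have numerically equivalent pullbacks to $C_j$.
Hence $K_X\equiv K_Y$ on the image $\Gamma_j\subset X\times Y$ of the map $(x_0,y_j)$.
The countably many closed sets $\Gamma_j$ cover the closed points of the irreducible complex variety $X^\circ\times_{B^\circ}Y^\circ$.
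One of them therefore contains this variety and its closure.
\end{proof}

\begin{lemma}\label{lem:generic-equivalence}
Let $f$ and $g$ be any maps as in the first assertion of Lemma \ref{lem:two-maps}.
Then their generic fibers are derived equivalent over $K=\bC(B^\circ)$.
\end{lemma}
\begin{proof}
Write $B^\circ=\Spec A$ and $\cP^\circ=\cP|_{X^\circ\times Y^\circ}$.
By \eqref{eq:saturated}, the support of $\cP^\circ$ is proper over both factors, and convolution of $\cP$ with its inverse commutes with restriction to the open sets.
Thus $\cP^\circ$ is an invertible kernel and gives an equivalence $\Phi^\circ\colon D^b(X^\circ)\to D^b(Y^\circ)$.
Convolution with $\cP^\circ$ also gives an isomorphism
\[
A=H^0(\cO_{X^\circ})=\End(\cO_{\Delta_{X^\circ}})\longrightarrow\End(\cP^\circ),
\]
which sends $a$ to multiplication by $f^*a$.

For $a\in A$, multiplication by $g^*a$ on $\cP^\circ$ is therefore multiplication by $f^*a'$ for some $a'\in A$.
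The function $g^*a-f^*a'$ kills the cohomology sheaves of $\cP^\circ$, so it vanishes on their support.
This support lies in the fiber product and surjects onto $B^\circ$.
Hence $a'=a$, and $\Phi^\circ$ is $A$-linear.
The categories $D^b(X_\eta)$ and $D^b(Y_\eta)$ are obtained from $D^b(X^\circ)$ and $D^b(Y^\circ)$ by applying $-\otimes_AK$ to the morphism groups.
The lemma follows.
\end{proof}

\begin{proposition}\label{prop:necessary}
Derived equivalent smooth projective varieties have crepant fibrations over a common pair $(B,D)$ with derived equivalent generic fibers.
If $K_X\not\equiv0$, then $\dim B\ge1$.
\end{proposition}
\begin{proof}
Take $f$ and $g$ from Lemma \ref{lem:two-maps}.
Choose a smooth projective compactification $B$ of $B^\circ$ to which the induced maps to the Hilbert schemes of $X$ and $Y$ extend.
Then the graph closures $W_X$ and $W_Y$ are flat over $B$.
So is $W_X\times_BW_Y$, and therefore $X^\circ\times_{B^\circ}Y^\circ$ is dense in it.
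By Lemma \ref{lem:two-maps},
\begin{equation}\label{eq:agree}
K_X\equiv K_Y\quad\text{on }W_X\times_BW_Y .
\end{equation}

Let $L$ be an ample divisor on $Y$, let $d$ be the relative dimension of $q\colon W_Y\to B$, and let $e>0$ be the degree of $L^d$ on a fiber of $q$.
Put
\[
D=\tfrac1e\,q_*(K_Y\cdot L^d\cdot[W_Y]).
\]
Let $C\to W_X$ be a morphism from a smooth projective curve and put $V=C\times_BW_Y$.
Since $q$ is flat, the formation of $D$ commutes with pullback to $C$.
Using \eqref{eq:agree}, we get
\[
e\,(D\cdot C)=K_Y\cdot L^d\cdot[V]=K_X\cdot L^d\cdot[V]=e\,(K_X\cdot C).
\]
Thus $K_X\equiv D$ on $W_X$.
By \eqref{eq:agree} again, $K_Y\equiv D$ on $W_X\times_BW_Y$, and hence on $W_Y$.

The generic fibers are derived equivalent by Lemma \ref{lem:generic-equivalence}.
If $B$ is a point, then $K_X\equiv0$.
\end{proof}

\section{Partners of the generic fiber}\label{sec:generic}

Let $K$ be a finitely generated extension of $\bC$.
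A bar denotes base change to an algebraic closure $\bar K$.
As $\bar K$ is abstractly isomorphic to $\bC$, results on complex varieties apply over it.

Let $S$ be a smooth projective curve or surface over $K$ with $K_{\bar S}\equiv0$, and let $T$ be a Fourier--Mukai partner of $S$ over $K$.
For an equivalence $\Phi\colon D^b(T)\to D^b(S)$, let $v_\Phi$ be the numerical class of $\Phi(\cO_t)$, where $t\in\bar T$ is a closed point.

\begin{proposition}\label{prop:generic}
One can choose $\Phi$ so that $v_\Phi$ has positive rank or is the class of a nonzero sheaf, and so that the following holds.
Let $H$ be an ample divisor and $G$ a nonzero vector bundle on $S$ for which $v_\Phi$ is coprime.
Then there is a sheaf $\cE$ on $T\times_KS$, flat over $T$, such that $\Phi_\cE$ is an equivalence and the geometric fibers of $\cE$ are stable of class $v_\Phi$.
\end{proposition}

Let $n$ be the order of $\omega_{\bar S}$, which is also the order of $\omega_{\bar T}$.
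Denote both canonical covers $\widetilde S\to\bar S$ and $\widetilde T\to\bar T$ by $\pi$.
By \cite[Section 4]{BM17}, any equivalence $\Phi$ lifts over $\bar K$ to an equivalence
\[
\widetilde\Phi\colon D^b(\widetilde T)\to D^b(\widetilde S),\qquad
\pi_*\widetilde\Phi\cong\Phi\pi_*,\qquad \pi^*\Phi\cong\widetilde\Phi\pi^* .
\]
When $n=2$, the lift commutes with the covering involutions.

On $\widetilde S$ we use the stability defined by $\pi^*G$ and $\pi^*H$.
The functor $\pi_*$ preserves $r$ and the twisted Hilbert polynomial, while $\pi^*$ multiplies both by $n$.
In particular, a sheaf on $\bar S$ is semistable if its pullback is.
The variety $\widetilde S$ is an elliptic curve, an abelian surface or a K3 surface.

\subsection{Abelian canonical cover}

\begin{lemma}\label{lem:abelian}
If $\widetilde S$ is an elliptic curve or an abelian surface, then each $\widetilde\Phi(\cO_{\tilde t})$ is a shift of a sheaf which is semistable for every polarization and twist.
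\end{lemma}
\begin{proof}
Put $E=\widetilde\Phi(\cO_{\tilde t})$.
It is indecomposable.
On an elliptic curve, every complex is the sum of its shifted cohomology sheaves, and torsion and Harder--Narasimhan filtrations split.
This proves the lemma for curves.

On an abelian surface we argue as in \cite{Muk, BM01}.
Write $e(F)=\dim\Ext^1(F,F)$, so that $e(E)=2$.
For a nonzero sheaf $F$, the number $e(F)$ is even by Serre duality and Riemann--Roch.
If it were zero, then $F$ would be invariant under translations, hence locally free, and also invariant under $\Pic^0$.
Taking determinants shows that this is impossible.
So $e(F)\ge2$.

The spectral sequence for the cohomology sheaves of a complex on a surface gives $\sum_ie(\cH^i(E))\le e(E)$.
Thus $E$ is a sheaf up to shift.
If it were not semistable, its torsion or Harder--Narasimhan filtration would give $0\ne F\subsetneq E$ with $\Hom(F,E/F)=0$.
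Mukai's inequality \cite[Section 2]{Muk} then gives $e(F)+e(E/F)\le e(E)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:generic} when $\widetilde S$ is not a K3 surface]
Take any $\Phi$.
The shift in Lemma \ref{lem:abelian} is locally constant in $\tilde t$, so we may assume that it is zero.
Then
\[
\pi^*\Phi(\cO_t)\cong\bigoplus_{\pi(\tilde t)=t}\widetilde\Phi(\cO_{\tilde t})
\]
is a sum of semistable sheaves of the same numerical class.
Hence $\Phi(\cO_t)$ is a semistable sheaf.
It is stable by Lemma \ref{lem:fine}.
By \cite[Lemma 4.3]{Bri99}, the kernel of $\Phi$ is a sheaf flat over $T$, and we take it as $\cE$.
\end{proof}

\subsection{K3 canonical cover}
Now let $\widetilde S$ be a K3 surface, so that $n\in\{1,2\}$.
Then $\widetilde T$ is also a K3 surface.
We write $\iota$ for the generator of either covering group, which is the identity when $n=1$.

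\begin{lemma}\label{lem:rank}
There is an equivalence $\Phi$ over $K$ such that $v_\Phi$ has positive rank.
\end{lemma}
\begin{proof}
By shifting, it suffices to make the rank nonzero.
Suppose that $v=v_\Phi$ has rank zero.
Since $\chi(v,v)=0$, we have $c_1(v)^2=0$.
Let $H$ be ample on $S$.
If $c_1(v)\cdot H=0$, then $c_1(v)\equiv0$ by the Hodge index theorem, and then $\chi(v)\ne0$ because $v\ne0$.
So in all cases we may assume that $\chi(v)\ne0$ after tensoring by a multiple of $H$.

Let $R$ be the integral functor defined over $K$ by the sheaf
\[
\ker\Bigl(\bigoplus_{i=0}^{n-1}\omega_S^{-i}\boxtimes\omega_S^{i}\longrightarrow\cO_\Delta\Bigr).
\]
It sends $\cO_{\pi(\tilde s)}$ to $\pi_*I_{\tilde s}$, where $I_{\tilde s}$ is the ideal sheaf of the point $\tilde s\in\widetilde S$.
These ideal sheaves are simple and pairwise orthogonal.
Hence $R$ is an equivalence by Theorem \ref{thm:criterion}; compare \cite[Section 5]{BM17}.
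The rank of $R(v)$ is $n\chi(v)-\rk v\ne0$, so we replace $\Phi$ by $R\Phi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:generic} when $\widetilde S$ is a K3 surface]
Choose $\Phi$ as in Lemma \ref{lem:rank}, and let $G$ and $H$ be such that $v=v_\Phi$ is coprime.
Put $P=P_G(v)$.

\emph{Step 1: a moduli space on the cover.}
The Mukai vector $\tilde v$ of $\widetilde\Phi(\cO_{\tilde t})$ is primitive, isotropic, $\iota$-invariant and of positive rank.
It is coprime because $\pi_*\tilde v=v$.
Let $N$ be the moduli space of semistable sheaves on $\widetilde S$ with Mukai vector $\tilde v$.
By Lemma \ref{lem:fine}, it is projective and fine, and all its points are stable.

The space $N$ is nonempty, by the following results collected in \cite[Section 6]{BaM}.
A primitive Mukai vector of square at least $-2$ is the class of a semistable object for every stability condition in Bridgeland's distinguished component.
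If the rank and the $\beta$-twisted slope are positive, then for $s\gg0$ the $\sigma_{\beta,s\pi^*H}$-semistable objects of this class are, up to shift, the $\beta$-twisted Gieseker semistable sheaves.
We take $\beta=c_1(\pi^*G)/\rk G-j\pi^*H$ with $j\gg0$.
For torsion-free sheaves, $\beta$-twisted stability then coincides with ours.

By \cite{Muk}, $N$ is smooth of dimension two.
Let $\cF$ be a universal sheaf.
Its fibers are pairwise orthogonal by stability, Serre duality and $\tilde v^2=0$.
By Theorem \ref{thm:criterion}, each component of $N$ is derived equivalent to $\widetilde S$ through $\cF$.
The fibers over one component thus form a spanning class, so there is no other component.
Hence $N$ is a K3 surface.
The automorphism $\iota$ acts on $N$, since it preserves $\tilde v$, $\pi^*G$ and $\pi^*H$.

\emph{Step 2: identification with $\widetilde T$.}
The equivalence $\widetilde\Phi^{-1}\Phi_\cF\colon D^b(N)\to D^b(\widetilde T)$ preserves the Mukai vector $p$ of a point.
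It therefore induces, on $p^\perp/\bZ p$, a Hodge isometry
\[
\psi\colon H^2(N,\bZ)\longrightarrow H^2(\widetilde T,\bZ).
\]
Tensoring by a line bundle acts trivially on $p^\perp/\bZ p$.
So $\psi$ is independent of the choice of $\cF$, and it commutes with $\iota$.

There are a unique sign $\epsilon$ and a unique element $w$ of the Weyl group of $\widetilde T$ such that $\epsilon w\psi$ preserves the ample cones.
By the Torelli theorem, there is a unique isomorphism $h\colon\widetilde T\to N$ with
\begin{equation}\label{eq:torelli}
h^*=\epsilon w\psi .
\end{equation}
By uniqueness, $h$ commutes with $\iota$.

For $t=\pi(\tilde t)$ put $E_t=\pi_*\cF_{h(\tilde t)}$.
Its isomorphism class depends only on $t$, its numerical class is $v$, and $E_t\otimes\omega_{\bar S}\cong E_t$.
Moreover
\[
\pi^*E_t\cong\bigoplus_{\pi(\tilde t)=t}\cF_{h(\tilde t)} .
\]
Thus $E_t$ is semistable, and stable by Lemma \ref{lem:fine}.
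By adjunction, the $E_t$ are pairwise orthogonal.
The family $\pi_*\cF_{h(\tilde t)}$ defines an $\iota$-invariant morphism from $\widetilde T$ to the moduli scheme, and hence a morphism
\[
u\colon\bar T\longrightarrow\cM_S(P)_{\bar K},\qquad t\longmapsto[E_t].
\]

\emph{Step 3: descent to $K$.}
A lift of the identity functor sends each skyscraper sheaf to a skyscraper sheaf over the same point of $\bar T$.
So two lifts of $\Phi$ differ by a covering transformation and a tensor product with a line bundle on $\widetilde T$.
Changing the lift replaces $h$ by $h$ or $h\iota$, and does not change $u$.

The isometry $\psi$ is induced by an algebraic cycle, and the Weyl group and the ample cones are defined in terms of divisors.
Equation \eqref{eq:torelli} can therefore be read in $\ell$-adic cohomology, where it still determines $h$.
Thus $u$ depends only on $\Phi$, $G$ and $H$, and not on the identification $\bar K\cong\bC$.
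These data are defined over $K$, so $u$ commutes with $\Gal(\bar K/K)$.
It descends to a morphism $T\to\cM_S(P)$.

Let $\cE$ be the pullback of the universal sheaf given by Lemma \ref{lem:fine}.
Its geometric fibers are the sheaves $E_t$, so $\Phi_\cE$ is an equivalence by Theorem \ref{thm:criterion}.
\end{proof}

\section{Classification of partners}\label{sec:classification}

We now prove the extension theorem and deduce the classification from it.

\begin{theorem}\label{thm:extension}
Let $X$ be a smooth projective threefold with a crepant fibration over $(B,D)$, where $\dim B\ge1$, and let $T$ be a Fourier--Mukai partner of $X_\eta$.
Then, for suitable $G$, $H$ and $P$, the moduli scheme $\cM_X(P)$ is fine and has a connected component $M$ with the following properties.
\begin{enumerate}
\item $M$ is a smooth projective threefold, and the universal sheaf induces an equivalence $D^b(M)\cong D^b(X)$.
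\item $M$ has a crepant fibration over $(B,D)$ with $M_\eta\cong T$.
\end{enumerate}
\end{theorem}

If $\dim B=3$, we take $M=X$, viewed as the moduli space of skyscraper sheaves.
Assume from now on that $\dim B$ is one or two.

\subsection{Construction of the moduli space}
Put $K=\bC(B)$ and $S=X_\eta$.
Choose $\Phi\colon D^b(T)\to D^b(S)$ as in Proposition \ref{prop:generic}, and put $v=v_\Phi$.
Fix any ample divisor $H$ on $X$.

\begin{lemma}\label{lem:twist}
There is a nonzero vector bundle $G$ on $X$ such that $v$ is coprime for $G|_S$ and $H|_S$.
\end{lemma}
\begin{proof}
We have $\chi(\Phi(\cO_T),v)=\chi(\cO_{\bar T},\cO_t)=1$.
Coherent sheaves on $S$ extend to $X$, where they have finite locally free resolutions.
So there are nonzero vector bundles $G_1$ and $G_2$ on $X$ with $[\Phi(\cO_T)]=[G_1|_S]-[G_2|_S]$.
Let $r=r(v)>0$, which does not depend on the twist, and put
\[
G=G_1\oplus G_2^{\oplus(r-1)} .
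\]
Then $\chi(G|_S,v)=1+r\chi(G_2|_S,v)$ is prime to $r$.
\end{proof}

Fix such a $G$ and put $P=P_G(v)$.
Every sheaf on $X$ with polynomial $P$ is coprime, whatever its support.
By Lemma \ref{lem:fine}, $\cM_X(P)$ is a fine projective moduli scheme of stable sheaves.

Let $\cE$ be the sheaf given by Proposition \ref{prop:generic}.
After shrinking $B^\circ$, the variety $T$ spreads out to a smooth projective morphism $M^\circ\to B^\circ$ with connected fibers, and $\cE$ spreads out to a sheaf on $M^\circ\times_{B^\circ}X^\circ$ which is flat over $M^\circ$.
Shrinking further, we may assume that all its fibers are stable and that it induces an equivalence over every $b\in B^\circ$.

Pushforward along $X_b\hookrightarrow X$ does not change the subsheaves of a sheaf or their polynomials.
We therefore obtain a morphism
\[
u\colon M^\circ\longrightarrow\cM_X(P),
\]
which is injective on closed points.
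Let $M$ be the closure of its image, with the reduced structure.
It is an integral projective threefold.
Let $\cU$ be the restriction of the universal sheaf to $M\times X$.

Choose a projective variety $M'$ containing $M^\circ$ as a dense open subset, such that the maps from $M^\circ$ extend to morphisms
\[
a\colon M'\to M,\qquad c\colon M'\to B .
\]
The map $a$ is surjective.
Since $M^\circ\to B^\circ$ is proper, $c^{-1}(B^\circ)=M^\circ$.

\begin{lemma}\label{lem:limit-support}
For every $m'\in M'$ we have $\Supp\cU_{a(m')}\subset X_{c(m')}$.
\end{lemma}
\begin{proof}
The pullback of $\cU$ to $M'\times X$ is flat over the integral scheme $M'$.
So each component of its support dominates $M'$.
Over $M^\circ$ this support lies in the closed set $\{(m',x)\mid(x,c(m'))\in W_X\}$.
Hence all of it does.
\end{proof}

\begin{lemma}\label{lem:omega}
For every $m\in M$ we have $\cU_m\otimes\omega_X\cong\cU_m$.
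\end{lemma}
\begin{proof}
For $b\in B^\circ$ we have $\omega_X|_{X_b}\cong\omega_{X_b}$.
So the assertion holds on $u(M^\circ)$ by Theorem \ref{thm:criterion}.
By semicontinuity, $\Hom(\cU_m,\cU_m\otimes\omega_X)\ne0$ for every $m\in M$.

By Lemmas \ref{lem:fibers} and \ref{lem:limit-support}, $\omega_X$ is numerically trivial on $\Supp\cU_m$.
Tensoring by a numerically trivial line bundle preserves Euler characteristics \cite{Kle}.
Thus $P_G(F\otimes\omega_X)=P_G(F)$ for every subsheaf $F\subset\cU_m$.
It follows that $\cU_m\otimes\omega_X$ is stable with polynomial $P$.
Any nonzero map to it from $\cU_m$ is an isomorphism.
\end{proof}

\begin{lemma}\label{lem:orthogonal}
If $m_1\in u(M^\circ)$ and $m_2\in M\setminus\{m_1\}$, then $\cU_{m_1}$ and $\cU_{m_2}$ are orthogonal.
\end{lemma}
\begin{proof}
The sheaf $\cU_{m_1}$ is supported on a fiber $i\colon X_b\hookrightarrow X$ with $b\in B^\circ$.
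Write $m_2=a(m')$.
If $c(m')\ne b$, then the two supports are disjoint by Lemmas \ref{lem:fibers} and \ref{lem:limit-support}.

If $c(m')=b$, then $m'\in M^\circ$.
The two sheaves are then $i_*E_1$ and $i_*E_2$, where $E_1$ and $E_2$ are orthogonal on $X_b$.
The normal bundle of $X_b$ is trivial, so each cohomology sheaf of $i^*i_*E_1$ is a direct sum of copies of $E_1$.
Therefore
\[
\Ext^*_X(i_*E_1,i_*E_2)=\Ext^*_{X_b}(i^*i_*E_1,E_2)=0 .
\]
The same holds with the indices exchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extension}]
The set $u(M^\circ)$ contains a dense open subset of $M$.
By Lemmas \ref{lem:omega} and \ref{lem:orthogonal}, Proposition \ref{prop:appendix} applies.
It shows that $M$ is a connected component of $\cM_X(P)$ and proves (1).

The map $u$ is an injective morphism between smooth threefolds, so it is an open immersion.
Thus $M\supset M^\circ\to B^\circ$ satisfies the first condition of Definition \ref{def:crepant}, and its generic fiber is $T$.

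Let $Z$ be the closure of $\Supp\cE\subset M^\circ\times_{B^\circ}X^\circ$ in $M'\times_BW_X$.
It maps into $\Supp\cU$, so Lemma \ref{lem:support} gives $K_M\equiv K_X\equiv D$ on $Z$.
It also surjects onto $M'$, and hence onto the graph closure $W_M$.
Therefore $K_M\equiv D$ on $W_M$, which proves (2).
\end{proof}

\subsection{Proof of the classification}

\begin{theorem}\label{thm:main}
For smooth projective threefolds $X$ and $Y$ with $K_X\not\equiv0$, the three conditions of Theorem \ref{thm:intro-main} are equivalent.
\end{theorem}
\begin{proof}
Condition (1) implies (2) by Proposition \ref{prop:necessary}.

Assume (2), and apply Theorem \ref{thm:extension} with $T=Y_\eta$.
The threefolds $M$ and $Y$ have crepant fibrations over $(B,D)$ with isomorphic generic fibers.
By Lemma \ref{lem:unique} and Theorem \ref{thm:flops}, they are connected by flops.
This is (3).

Assume (3).
Then $Y$ is $K$-equivalent to $M$, so $D^b(Y)\cong D^b(M)\cong D^b(X)$ by Theorems \ref{thm:flops} and \ref{thm:extension}.
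\end{proof}

\begin{corollary}\label{cor:iitaka}
Let $X$ and $Y$ be smooth projective minimal threefolds of positive Kodaira dimension, with Iitaka fibrations $X\to Z_X$ and $Y\to Z_Y$.
Then $D^b(X)\cong D^b(Y)$ if and only if there is a $\bC$-isomorphism $\bC(Z_X)\cong\bC(Z_Y)$ over which the generic fibers are derived equivalent.
\end{corollary}
\begin{proof}
Let $\Gamma$ be the support of the kernel of an equivalence.
By abundance, $K_X$ and $K_Y$ are pullbacks of ample $\bQ$-divisors on $Z_X$ and $Z_Y$.
By Lemma \ref{lem:support}, the surjections $\Gamma\to Z_X$ and $\Gamma\to Z_Y$ have connected fibers and contract the same curves.
So they have the same fibers.
Since the bases are normal, the image of $\Gamma$ in $Z_X\times Z_Y$ is the graph of an isomorphism.
Thus \eqref{eq:saturated} holds over a small affine open subset of the common base, and Lemma \ref{lem:generic-equivalence} applies.

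Conversely, apply Theorem \ref{thm:extension} to the Iitaka fibration of $X$, with $T$ the generic Iitaka fiber of $Y$.
The resulting partner $M$ is birational to $Y$, and $K_M$ is nef because $D$ is.
Birational minimal models are $K$-equivalent \cite[Lemma 4.4]{Kaw}.
Hence $D^b(Y)\cong D^b(M)\cong D^b(X)$.
\end{proof}

\subsection{Fibrations over curves and surfaces}
The statements below also apply to Calabi--Yau threefolds.

\begin{corollary}\label{cor:curve}
In Theorem \ref{thm:extension}, suppose that $B$ is a curve.
Then $X\to B$ and $M\to B$ are morphisms, and their scheme-theoretic fibers over every closed point are derived equivalent.
\end{corollary}
\begin{proof}
A point of indeterminacy of a map to a curve lies in $X_b$ for every $b$, which Lemma \ref{lem:fibers} excludes.
The same holds for $M$.
Both morphisms are flat.
The ideal of $M\times_BX$ kills $\cU$ over $M^\circ$, and hence everywhere, because $\cU$ is flat over $M$.
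So $\cU$ is a relative kernel.
It has finite Tor-dimension over $M$ and $X$, since these are smooth.
An equivalence with such a kernel between flat projective $B$-schemes restricts to an equivalence on every closed fiber \cite[Proposition 2.15]{HLS}.
\end{proof}

\begin{example}
Let $X\to B$ be a crepant K3 fibration of a smooth projective threefold over a curve.
Suppose that it has a section, and that the geometric generic fiber has Picard group $\bZ L$ with $L^2=2d$ and $d>1$.
For each factorization $d=rs$ into coprime positive integers with $r<s$, the moduli space of stable sheaves with Mukai vector $(r,L,s)$ is defined over $\bC(B)$.
It is fine, because the structure sheaves of $X_\eta$ and of its rational point pair with this vector to $r+s$ and $r$.
These K3 surfaces are pairwise non-isomorphic \cite{HLOY}.
If $d$ has $k$ distinct prime factors, we obtain $2^{k-1}$ smooth projective threefolds which are derived equivalent to $X$ and pairwise non-birational over $B$.
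No condition on the degenerate fibers is needed.
\end{example}

\begin{example}
Let $X\to Z$ be a genus one fibration of a smooth projective threefold as in Example \ref{ex:morphism}.
The surface $Z$ may be singular, and there may be two-dimensional or multiple fibers.
If $k$ is prime to the index of $X_\eta$, then $\Pic^k(X_\eta)$ is a fine moduli space and a partner of $X_\eta$.
By Theorem \ref{thm:extension}, it has a smooth projective model which is derived equivalent to $X$.
\end{example}

\appendix
\section{A criterion for equivalence}\label{sec:appendix}

The following is the three-dimensional case of \cite[Theorem 6.1]{BM02}, except that we do not assume the Kodaira--Spencer maps to be surjective.
We include the argument of \cite{BM02, BKR} to show that injectivity suffices.
It relies on one result from commutative algebra.

\begin{theorem}[{\cite[Corollary 5.6]{BM02}, \cite{BI}}]\label{thm:regular}
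Let $M$ be an irreducible quasi-projective scheme of dimension $n$, let $m\in M$ be a closed point, and let $Q\in D^b(M)$.
Suppose that $\cH^0(Q)\cong\cO_m$, and that $\Hom(Q,\cO_z[i])=0$ unless $z=m$ and $0\le i\le n$.
Then $M$ is smooth at $m$.
\end{theorem}

\begin{proposition}\label{prop:appendix}
Let $X$ be a smooth projective threefold and let $\cM$ be a fine projective moduli scheme of stable sheaves on $X$ with a fixed polynomial.
Let $M\subset\cM$ be an integral closed subscheme of dimension three, and let $\cU$ be the universal sheaf on $M\times X$.
Assume the following.
\begin{enumerate}
\item $\cU_m\otimes\omega_X\cong\cU_m$ for every $m\in M$.
\item There is a dense open subset $U\subset M$ such that $\cU_m$ and $\cU_z$ are orthogonal for all $m\in U$ and $z\in M\setminus\{m\}$.
\end{enumerate}
Then $M$ is a smooth connected component of $\cM$, and $\Phi_\cU\colon D^b(M)\to D^b(X)$ is an equivalence.
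\end{proposition}
\begin{proof}
The sheaf $\cU$ is perfect, since it is flat over $M$ and $X$ is smooth.
So there is a perfect complex on $M\times M$ whose derived fiber at $(m,z)$ computes $\Ext^*(\cU_m,\cU_z)$.
For $m\ne z$, the groups in degrees $0$ and $3$ vanish by stability, Serre duality and (1).
Away from the diagonal, the complex is therefore locally a map between two vector bundles.
By (2), this map is an isomorphism outside $(M\setminus U)^2$, which has codimension at least two.
A determinant cannot vanish on a nonempty set of codimension at least two.
Hence all the sheaves $\cU_m$ are pairwise orthogonal.

The functor $\Phi_\cU$ has a left adjoint $\Psi$, with kernel $\cU^\vee\otimes\omega_X[3]$.
Fix $m\in M$ and put $Q=\Psi\Phi_\cU(\cO_m)$.
Then
\[
\Hom(Q,\cO_z[i])=\Ext^i(\cU_m,\cU_z).
\]
This group vanishes unless $z=m$ and $0\le i\le3$, and it equals $\bC$ for $z=m$ and $i=0$.
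So $Q$ has no cohomology in positive degrees, and $\cH^0(Q)\cong\cO_{M,m}/I$ for an ideal $I$ contained in the maximal ideal $\fm$.

The counit $Q\to\cO_m$ induces maps
\[
\Ext^1(\cO_m,\cO_m)\longrightarrow\Ext^1(\cH^0(Q),\cO_m)\longrightarrow\Hom(Q,\cO_m[1])=\Ext^1(\cU_m,\cU_m).
\]
Their composite is the Kodaira--Spencer map \cite[Lemma 4.4]{Bri99}.
It is injective because $M$ is a subscheme of $\cM$.
The first map is dual to $I/\fm I\to\fm/\fm^2$, so $I=\fm$ by Nakayama's lemma.
By Theorem \ref{thm:regular}, $M$ is smooth.

Theorem \ref{thm:criterion} now shows that $\Phi_\cU$ is an equivalence.
In particular, the tangent space $\Ext^1(\cU_m,\cU_m)$ of $\cM$ has dimension three at every $m\in M$.
So $M$ is open in $\cM$.
\end{proof}

\end{document}
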